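\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\dBr}{\mathsf{dBr}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\bk}{\bar{\kappa}}
\newcommand{\ul}{\underline}
\DeclareMathOperator*{\holim}{holim}

\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
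\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{MainCor}[MainThm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{On the stable range for the cohomology of Torelli groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $2n\geq 6$ we prove that the stable presentations of the rational cohomology rings of the Torelli groups of $\#^g S^n\times S^n$ hold up to degree about $ng$ if $n$ is even, and $ng/2$ if $n$ is odd. The main tool is a spectral sequence leading from the stable cohomology to the homology in any genus $g\geq 2$, in all degrees. We deduce rational homological stability of slope $1$ for the diffeomorphism groups.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

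This paper takes up the calculations of Kupers and Randal-Williams \cite{KRW} and of Randal-Williams \cite{RW}, and asks in which degrees they are valid. Let $W_g:=\#^g S^n\times S^n$, and suppose throughout that $2n\geq 6$ and $g\geq 2$. The orientation-preserving diffeomorphisms of $W_g$ act on $H_n(W_g;\bZ)$ through a finite-index subgroup $G'_g$ of $\mathrm{Sp}_{2g}(\bZ)$ ($n$ odd) or $\mathrm{O}_{g,g}(\bZ)$ ($n$ even). The kernel of this action is the \emph{Torelli group} $\Tor^+(W_g)$, and $\Tor^+(W_g,*)$ and $\Tor(W_g,D^{2n})$ are its subgroups fixing a point and a disc. Homology and cohomology have rational coefficients unless others are shown.

Theorem A of \cite{RW} presents the ring $H^*(B\Tor^+(W_g))$ in an unspecified range of degrees which grows with $g$. Explicit ranges for $\Tor(W_g,D^{2n})$ are discussed in \cite[Section 9]{KRW}. Both arguments use the stability theorem of Galatius and Randal-Williams \cite{GRW18}, which applies in degrees $*\leq (g-3)/2$, and Borel's theorem on the cohomology of $G'_g$, which applies only in degrees less than $g$. So even with a better stability theorem they would give a range of slope at most $1$. We will show that the slope may be taken proportional to the dimension. Put
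$$N=N(n,g):=\begin{cases} n(g+1)-1 & \text{if $n$ is even,}\\[2pt] \tfrac{n}{2}(g+2)-1 & \text{if $n$ is odd.}\end{cases}$$

We keep the notation of \cite{RW}. Thus $H(g):=H^n(W_g)$ has intersection form $\lambda$ and bases $\{a_i\}$, $\{a_i^\#\}$ with $\lambda(a_i^\#,a_j)=\delta_{ij}$, and $\chi:=2+(-1)^n2g$. For $c\in\cW:=H^*(B\SO(2n))=\bQ[e,p_1,\ldots,p_{n-1}]$ and $v\in H(g)^{\otimes r}$ there is a modified twisted Miller--Morita--Mumford class
$$\bk_c(v)\in H^{|c|+n(r-2)}(B\Tor^+(W_g)),$$
linear in $c$ and in $v$. Those of degree $\leq 0$ are scalars: $\bk_1(v_1\otimes v_2)=\lambda(v_1,v_2)$, $\bk_e=\chi$, and the others vanish. Let $R$ be the graded-commutative algebra generated by symbols $\bk_c(v)$ obeying these conventions, subject to
\begin{enumerate}[(i)]
\item $\bk_c(v_{\sigma(1)}\otimes\cdots\otimes v_{\sigma(r)})=\sign(\sigma)^n\,\bk_c(v_1\otimes\cdots\otimes v_r)$,
\item $\bk_e(v_1)=0$,
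\item $\begin{aligned}[t]\textstyle\sum_i\bk_x(v\otimes a_i)\bk_y(a_i^\#\otimes w)&=\bk_{xy}(v\otimes w)+\tfrac{1}{\chi^2}\bk_{e^2}\bk_x(v)\bk_y(w)\\ &\qquad-\tfrac1\chi\bigl(\bk_{ex}(v)\bk_y(w)+\bk_x(v)\bk_{ey}(w)\bigr),\end{aligned}$
\item $\sum_i\bk_x(v\otimes a_i\otimes a_i^\#)=\tfrac{\chi-2}{\chi}\bk_{ex}(v)+\tfrac1{\chi^2}\bk_{e^2}\bk_x(v)$,
\item $\bk_{\cL_j}=0$ for the Hirzebruch classes $\cL_j$.
\end{enumerate}
This is the algebra of \cite[Theorem A]{RW}.

\begin{MainThm}\label{thm:A}
For $2n\geq 6$ and $g\geq 2$ the $G'_g$-equivariant ring homomorphism $R\to H^*(B\Tor^+(W_g))$ is an isomorphism in degrees $*<N(n,g)$, and is injective in degrees $*<N(n,g)+1$.
\end{MainThm}

The same range is obtained for $\Tor^+(W_g,*)$ in Section \ref{sec:closed}. Both cases follow from a result about $\Tor(W_g,D^{2n})$ which involves no restriction on the degree. In \cite{KRW} a ring homomorphism $\Phi_g\colon\bar A_g\to H^*(B\Tor(W_g,D^{2n}))$ is constructed and shown to be stably an isomorphism. The degree $q$ part of $\bar A_g$ is dual to $\Hom_{\dBr}(\bar\cP^q,K_H)$, where $\bar\cP^q$ and $K_H$ are modules over the downward Brauer category, made from labelled partitions and from the tensor powers of $H:=H_n(W_g)$ respectively (see Section \ref{sec:alg}). It turns out that all unstable behaviour is accounted for by the derived functors of this $\Hom$.

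\begin{MainThm}\label{thm:B}
For $2n\geq 6$ and $g\geq2$ there is a convergent spectral sequence of $G'_g$-representations
$$E_2^{p,q}=\Ext^p_{\dBr}(\bar\cP^q,K_H)\Longrightarrow H_{q-p}(B\Tor(W_g,D^{2n})),\qquad d_r\colon E_r^{p,q}\to E_r^{p+r,q+r-1},$$
whose edge homomorphism is dual to $\Phi_g$. It has $E_2^{p,q}=0$ whenever $p\geq1$ and $q-p<N$. Hence $\Phi_g$ is an isomorphism for $*<N$ and is injective for $*<N+1$.
\end{MainThm}

For odd $n$ we show in Section \ref{sec:odd} that $\Phi_g$ fails to be surjective in some degree less than $2ng$, and that $\Phi_2$ fails to be surjective in degree $N(n,2)$. So for odd $n$ the range in Theorem \ref{thm:B} is within a factor of $4$ of the best possible, and is the best possible in genus $2$. We do not determine the optimal slope, nor the differentials.

One can now reverse the direction of the argument in \cite{KRW}, and learn about diffeomorphism groups from Torelli groups. Write $V_\mu=V_\mu(H)$ for the symplectic or orthogonal representation attached to a partition $\mu$. Set $\eta:=0$ for odd $n$ and $\eta:=1$ for even $n$.

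\begin{MainCor}\label{cor:C}
For $2n\geq 6$, $g\geq 3+\eta$ and every partition $\mu$, the stabilisation map
$$H_*(B\Diff(W_g,D^{2n});V_\mu)\lra H_*(B\Diff(W_{g+1},D^{2n});V_\mu)$$
is an isomorphism for $*<g-\eta$.
\end{MainCor}

For constant coefficients Sierra \cite{Sierra} obtained slope $\frac{3n-6}{3n-5}$ for odd $n$ and conjectured that the slope should be at least $1$; Corollary \ref{cor:C} confirms this. Krannich \cite{Krannich} had obtained slope $1$ in degrees bounded in terms of $n$. For surfaces, ranges independent of $\mu$ are due to Miller, Patzt, Petersen and Randal-Williams \cite{MPPRW}.

Two other results should be compared with ours. For $2n=2$, where our method does not apply, Gaifullin \cite{Gaifullin} has recently proved the finiteness and algebraicity needed to make the stable calculation unconditional. The closest precedent for our range is the theorem of Felder, Naef and Willwacher \cite{FNW} that the Chevalley--Eilenberg cohomology of certain graph complexes, algebraic counterparts of the Torelli groups, is concentrated in degree $nw$ in each weight $w\leq g/3$. This would correspond to slope $n/3$.

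\subsection{Outline}
Section \ref{sec:alg} recalls the stable calculation and the derived specialisation functors of Sam, Snowden and Weyman \cite{SS,SSW}, which are the $\Ext$-groups above. Section \ref{sec:vanishing} proves the vanishing line. In Section \ref{sec:descent} we express the rational chains on $B\Tor(W_g,D^{2n})$ as a homotopy limit of chains on Torelli spaces of \emph{infinite} genus, for which the stable calculation holds in all degrees. The geometric input is the multiple disjunction theorem of Goodwillie and Klein \cite{GK}. The idea of obtaining stability from highly cartesian cubes of embedding spaces appears in the work of Gu\`es \cite{Gues}, and embedding calculus is combined with the stable cohomology of Torelli groups in \cite{KRWdiscs}, there in order to study discs. Theorem \ref{thm:A} and Corollary \ref{cor:C} are deduced in Section \ref{sec:consequences}.

\section{Characteristic classes and labelled partitions}\label{sec:alg}

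\subsection{Recollection on the stable calculation}\label{sec:stable}
Write $T_g:=B\Tor(W_g,D^{2n})$, and let $\cV:=\bQ[e,p_i\mid n<4i<4n]$, considered as a quotient of $\cW$. The universal $W_g$-bundle $\pi$ over $T_g$ has a section, and each $v\in H(g)$ extends uniquely to a class $\tilde v$ on the total space which vanishes on this section. Set $\kappa_c(v_1\otimes\cdots\otimes v_r):=\pi_!(c\,\tilde v_1\cdots\tilde v_r)$.

Let $A_g$ be the graded-commutative algebra generated by those symbols $\kappa_c(v)$, with $c\in\cV$, which have positive degree. They are to be linear in $c$ and $v$, symmetric in the sense of (i), and to satisfy
\begin{equation}\label{eq:rels}
\sum_i\kappa_x(v\otimes a_i)\kappa_y(a_i^\#\otimes w)=\kappa_{xy}(v\otimes w),\qquad \sum_i\kappa_x(v\otimes a_i\otimes a_i^\#)=\kappa_{ex}(v).
\end{equation}
Let $\bar A_g:=A_g/(\kappa_{\cL_j}\mid 4j>2n)$. We say that a statement holds \emph{stably} if it holds in each given degree for all large enough $g$.

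\begin{theorem}[{\cite[Theorem A]{KRW}, \cite[Theorems A and C]{KRWalg}}]\label{thm:KRW}
The space $T_g$ is nilpotent, and each $H^q(T_g)$ is a finite-dimensional algebraic $G'_g$-representation. The classes $\kappa_c(v)$ define a ring homomorphism $\Phi_g\colon\bar A_g\to H^*(T_g)$, which is stably an isomorphism.
\end{theorem}

Let $W_{g,1}:=W_g\setminus\mathrm{int}(D^{2n})$. An embedding $W_{g,1}\subset W_{h,1}$ induces a map $T_g\to T_h$. The bundle pulled back along it is trivial outside $W_{g,1}$, so a class $\kappa_c(v)$ of positive degree pulls back to $\kappa_c(v|_{W_{g,1}})$. In this sense $\Phi_g$ is natural.

\subsection{Modules over the downward Brauer category}\label{sec:Brauer}
The objects of $\dBr$ are finite sets, and a morphism $S\to S'$ is an injection $S'\to S$ with a perfect matching of the complement of its image. A \emph{module} is a functor from $\dBr$ to $\bQ$-vector spaces. It is \emph{finite} if it has finite length. A finite module has a finite resolution by summands of finite sums of representable modules.

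We give $H$ the parity of $n$ and use the Koszul sign rule. Then $\omega=\sum_i a_i\otimes a_i^\#$ is a symmetric form on $H$, and contracting with it makes $K_H(S):=H^{\otimes S}$ a module. The simple modules are the twisted Specht modules $L_\mu:=S^\mu\otimes\sign^{n}$, supported on sets of size $|\mu|$, and $\Hom(L_\mu,K_H)=V_\mu(H)$ is Weyl's construction by traceless tensors.

Let $\cP(S)$ have as basis the partitions of $S$ into possibly empty parts, each labelled by a monomial of $\cV$. A part of size $k$ with label $c$ is given degree $|c|+n(k-2)$, and we require this to be positive. Contracting two elements of different parts deletes them, merges the parts and multiplies the labels. Contracting two elements of one part deletes them and multiplies the label by $e$. This makes $\cP=\bigoplus_q\cP^q$ a graded module, with a product given by disjoint union. Let $\bar\cP$ be its quotient by the ideal generated by the empty parts labelled by the $\cL_j$. The degree of a part is at least its size, so $\cP^q$ is finite and is supported on sets of size $\leq q$. A linear functional respects the relations \eqref{eq:rels} exactly when it commutes with contractions, so for every $g$
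\begin{equation}\label{eq:dual}
(A_g^q)^\vee=\Hom(\cP^q,K_H),\qquad (\bar A_g^q)^\vee=\Hom(\bar\cP^q,K_H).
\end{equation}

To compute $\Ext$-groups we use Schur--Weyl duality, as in \cite{SS}. Let $U$ be a vector space with basis $x_1,x_2,\ldots$, of finite dimension larger than the size of any set on which the finite modules in question are non-zero. Put $\fu:=\Sym^2U$ for odd $n$ and $\fu:=\Lambda^2U$ for even $n$. Then
$$M\longmapsto M\langle U\rangle:=\bigoplus_k\bigl(M(\{1,\ldots,k\})^\vee\otimes\sign^{n+1}\otimes U^{\otimes k}\bigr)_{\Sigma_k}$$
takes modules to $\GL(U)$-equivariant $\Sym(\fu)$-modules. It is an anti-equivalence from finite modules supported in sizes $\leq\dim U$ to finite-dimensional polynomial modules of degree $\leq\dim U$, and it sends $K_H$ to $\Lambda^*(U\otimes H(g))$. Larger sizes and degrees play no role in the following groups, so for finite $M$
\begin{equation}\label{eq:SW}
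\Ext^p(M,K_H)\cong\Ext^p_{\Sym(\fu)}\bigl(\Lambda^*(U\otimes H(g)),M\langle U\rangle\bigr)^{\GL(U)}.
\end{equation}

The action of $\fu$ on $\Lambda^*(U\otimes H(g))$ extends to the Lie algebra $\fu^\vee\oplus\mathfrak{gl}(U)\oplus\fu$, which is of type $C$ for odd $n$ and of type $D$ for even $n$ \cite{Howe}. Here the natural action of $\mathfrak{gl}(U)$ is shifted by $-g\cdot\mathrm{tr}$. We take as positive the roots $\epsilon_i-\epsilon_j$ with $i<j$ and the roots $-\epsilon_i-\epsilon_j$ of $\fu^\vee$. Then $\Lambda^*(U\otimes H(g))$ is a sum of irreducibles $\Lambda_\tau$ of highest weight $(\tau_i-g)_i$, for partitions $\tau$ with $\tau_1\leq g$ in type $C$ and $\tau_1+\tau_2\leq 2g$ in type $D$. The multiplicity space of $\Lambda_\tau$ is $V_{\tau^T}(H)$, where $\tau^T$ is the transposed partition.

Part (i) of the next lemma is a form of the modification rule of \cite{SSW}.

\begin{lemma}\label{lem:Kostant}
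Suppose that $\Ext^p(L_\mu,K_H)\neq0$ with $p\geq1$. Put $\nu:=\mu^T$ and $z_i:=\nu_i-g-i+\eta$.
\begin{enumerate}[(i)]
\item $p$ is the number of pairs $(i,j)$ with $i+\eta\leq j$ and $z_i+z_j>0$.
\item $|\mu|\geq g+2p$, and if $p\geq2$ then $|\mu|\geq 2g+2p$.
\end{enumerate}
In particular $\Hom(-,K_H)$ is exact on finite modules supported in sizes $\leq g+1$.
\end{lemma}

\begin{proof}
We have $L_\mu\langle U\rangle=S_\nu U$, so by \eqref{eq:SW} this Schur functor occurs in $H_p(\fu;\Lambda_\tau)$ for some $\tau$. The half-sum of the positive roots is $(\eta-i)_i$. By Kostant's theorem \cite{Kostant}, $z$ is obtained from the regular dominant weight $(\tau_i-g-i+\eta)_i$ by an element of the Weyl group of length $p$. This length is the number of positive roots which pair negatively with $z$, and $z$ is strictly decreasing. This gives (i).

In type $D$ replace $\tau_1$ by $2g-\tau_1$ if $\tau_1>g$. Then in either type $g\geq\tau_1\geq\tau_2\geq\cdots\geq0$, and the $j$th smallest of the numbers $|z_i|$ is $g+j-\eta-\tau_j$. Let $I$ be the set of $j$ for which this number comes from a positive $z_i$. By (i) we have $p=\sum_{j\in I}(j-\eta)$, and summing the $z_i$ gives
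$$|\mu|-2p=\sum_{j\notin I}\tau_j+\sum_{j\in I}(2g-\tau_j).$$
As $I\neq\emptyset$ the right-hand side is at least $g$. If $p\geq2$ then $I$ contains some $j\geq2$, and the first and $j$th terms add up to at least $\tau_1+2g-\tau_j\geq2g$.
\end{proof}

\subsection{Removing the Pontrjagin classes of low degree}\label{sec:low}
The classes $\kappa_{p_a}(v)$ can have degree as small as $1$, which would spoil our estimates, so we split them off. Let $\cV':=\bQ[e,p_i\mid 2n\leq4i<4n]$, and define $A'_g$, $\bar A'_g$, $\cP'$, $\bar\cP'$ as above using $\cV'$ and the images of the $\cL_j$ in it. Let
$$\Pi:=\bigoplus_{n<4a<2n}H(g)[4a-n]$$
be the graded vector space of the symbols $\kappa_{p_a}(v_1)$ with $n<4a<2n$.

\begin{lemma}\label{lem:split}
We have $\bar A_g/(\Pi)=\bar A'_g$, and this vanishes in degrees $0<*<n$. Stably, $\bar A_g$ is a free module over the free graded-commutative algebra $\Sym(\Pi)$.
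\end{lemma}

\begin{proof}
We claim that $\Sym(\Pi)\otimes A'_g\to A_g$ is an isomorphism. Extend the $\kappa_c$ with $c\in\cV'$ linearly over $\Sym(\Pi)$, set $\kappa_1(v_1\otimes v_2):=\lambda(v_1,v_2)$, and let $\xi_a:=\sum_i\kappa_{p_a}(a_i)\,a_i^\#$, an element of even degree in $\Sym(\Pi)\otimes H(g)$. Consider the assignment
$$\kappa_{c\,p_{b_1}\cdots p_{b_j}}(v)\longmapsto\kappa_c(\xi_{b_1}\otimes\cdots\otimes\xi_{b_j}\otimes v)\qquad(c\in\cV',\ n<4b_i<2n).$$
It respects \eqref{eq:rels}, because these relations are multilinear and the first remains true when a factor is $\lambda$. By the first relation it is inverse to the given map. It also shows that $\bar A_g/(\Pi)=\bar A'_g$.

Every monomial in the Pontrjagin classes of degree $4j$ occurs in $\cL_j$ with non-zero coefficient \cite{BB}. We have $p_n=e^2$, and each $j>n/2$ is a sum of integers between $n/2$ and $n$, so $\cL_j\neq0\in\cV'$ for these $j$. The generators of $A'_g$ of degree $<n$ are among the $\kappa_{p_j}$ with $n/2<j<n$, and for such $j$ the class $\cL_j\in\cV'$ is a multiple of $p_j$. This gives the vanishing.

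Having distinct degrees, the $\kappa_{\cL_j}$ are part of a set of polynomial generators of $\cP'(\emptyset)$, over which each $\cP'(S)$ is free. So their Koszul complex on $\cP'$ resolves $\bar\cP'$. By \eqref{eq:dual} and Lemma \ref{lem:Kostant}, their Koszul complex on $A'_g$ stably resolves $\bar A'_g$. Now filter the Koszul complex on $A_g=\Sym(\Pi)\otimes A'_g$ by the degree in $\Sym(\Pi)$. The associated graded stably resolves $\Sym(\Pi)\otimes\bar A'_g$, which is therefore stably the associated graded of $\bar A_g$.
\end{proof}

\section{A vanishing line}\label{sec:vanishing}

The goal of this section is the following estimate.

\begin{theorem}\label{thm:vanishing}
If $p\geq1$ and $\Ext^p(\bar\cP'^{\,q},K_H)\neq0$ then $q-p\geq N$.
\end{theorem}

In $\cP'$ a part of size $k\geq1$ has degree $n(k-2)$, with $k\geq3$, if its label is $1$, and has degree at least $nk$ otherwise. So a partition of degree $q$ has at most $3q/n$ elements and at most $q/n$ non-empty parts. In particular each composition factor $L_\mu$ of $\bar\cP'^{\,q}$ satisfies
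\begin{equation}\label{eq:size}
|\mu|\leq3q/n.
\end{equation}

\subsection{Proof of Theorem \ref{thm:vanishing} for even $n$}
Choose a composition factor $L_\mu$ with $\Ext^p(L_\mu,K_H)\neq0$, let $\nu=\mu^T$, and write $q/n=g+1+t$. The Specht module $S^\mu$ occurs in a permutation module induced from a Young subgroup with at most $q/n$ blocks, so $\nu_1\leq g+1+t$. By Lemma \ref{lem:Kostant} (i), $p$ counts the pairs $i<j$ with
\begin{equation}\label{eq:pairs}
\nu_i+\nu_j\geq2g+i+j-1.
\end{equation}
Such a pair has $i+j\leq2t+3$, so $t\geq0$. If all such pairs have $i\leq2$ then there are at most $(2t+1)+2t$ of them, so $p\leq4t+1$.

Otherwise $\nu_3+\nu_4\geq2g+6$, so $\nu_3\geq g+3$. A pair satisfying \eqref{eq:pairs} has $\nu_i\geq g+j$ or $\nu_j\geq g+i$, so the diagram of $\mu$ contains one of the boxes $(g+j,i)$ and $(g+i,j)$. These boxes are different for different pairs. The diagram also contains the three boxes $(g+i,i)$ with $i\leq3$, and at least $3g$ boxes in its first $g$ rows. Thus $|\mu|\geq3g+3+p$, and \eqref{eq:size} gives $p\leq3t$.

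In both cases $q-p\geq n(g+1)+nt-4t-1\geq N$, as $n\geq4$.\qed

\subsection{Proof of Theorem \ref{thm:vanishing} for odd $n$}
If $p\geq2$ then Lemma \ref{lem:Kostant} (ii) and \eqref{eq:size} give
$$q-p\geq\tfrac{2n}3(g+p)-p\geq\tfrac{2n}{3}(g+2)-2\geq N.$$
For $p=1$ composition factors would only give slope $n/3$, and we must use some of the module structure. For $k\geq1$ let
$$J_k:=\bigoplus_{0<m\leq k,\ m\equiv k\ (2)}\Sym^mU,$$
with $\fu=\Sym^2U$ acting by multiplication, and by zero on $\Sym^kU$. On tensor products $\fu$ acts as a Lie algebra.

\begin{lemma}\label{lem:Lefschetz}
Let $J=J_{k_1}\otimes\cdots\otimes J_{k_r}$ with $\sum_i(\lfloor k_i/2\rfloor+1)\leq g+1$. Then $\Ext^1_{\Sym(\fu)}(\Lambda_\tau,J)^{\GL(U)}=0$ for every partition $\tau$ with $\tau_1\leq g$.
\end{lemma}

\begin{proof}
Put $j:=g+1-\tau_1$ and $\tau^+:=(\tau_1+2j,\tau_2,\ldots)$. Let $f:=x_1^2\in\fu$; it is the lowering operator for the simple root $-2\epsilon_1$. By the standard presentation of a finite-dimensional irreducible module \cite[Theorem 21.4]{Humphreys}, $\Lambda_\tau$ is the quotient of the projective module $\Sym(\fu)\otimes S_\tau U$ by the equivariant submodule generated by $f^j\otimes v_\tau$, where $v_\tau$ is a highest weight vector. This generator is a highest weight vector for $\GL(U)$, of weight $\tau^+$. So it is enough to show that each highest weight vector of weight $\tau^+$ in $J$ is $f^j$ times one of weight $\tau$.

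Regard $J$ as the part of $\Sym(U\otimes\bQ^r)=\bQ[x_{a,i}]$ in the multidegrees $(m_1,\ldots,m_r)$ with $0<m_i\leq k_i$ and $m_i\equiv k_i\bmod 2$. Writing $t_i:=x_{1,i}$, the element $f$ acts as $\sum_it_i^2$. The highest weight vectors of weight $\tau^+$ in $\bQ[x_{a,i}]$ are spanned by products of minors of $(x_{a,i})$, with one minor on the first $h$ rows for each column of $\tau^+$ of height $h$. Such a product has the form $\Delta\cdot t^\alpha$, where $\Delta$ is a product of $\tau_2$ minors of size at least $2$, and
$$|\alpha|=b+j,\qquad b:=g+1-\tau_2.$$

Fix $\Delta$, and let $\beta$ be its multidegree, so that $|\beta|\geq2\tau_2$. Let $Y$ be the graded vector space spanned by those $t^\alpha$ for which $\alpha+\beta$ is a multidegree of $J$; we may suppose that $Y\neq 0$. Each exponent $\alpha_i$ runs through an arithmetic progression with difference $2$. Its midpoint $c_i$ is $\lfloor k_i/2\rfloor+1$ if $\beta_i=0$, and is at most $(k_i-\beta_i+1)/2$ if $\beta_i>0$. In both cases $c_i\leq\lfloor k_i/2\rfloor+1-\beta_i/2$, and so
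$$c:=\textstyle\sum_ic_i\leq g+1-\tau_2=b.$$
Now $Y$ is a tensor product of irreducible $\mathfrak{sl}_2$-modules with raising operators $t_i^2$, in which $Y_m$ has weight $m-c$. As $b\geq c$, the map $f^j\colon Y_{b-j}\to Y_{b+j}$ is onto. Since $\Delta\cdot Y_{b-j}$ consists of highest weight vectors of weight $\tau$, this proves the lemma.
\end{proof}

Filter $\bar\cP'^{\,q}$ by the number of non-empty parts. The only contractions which survive in the associated graded take place inside a part of size at least $3$. Under these, the pairs (size, label) fall into strings $(k,c),(k-2,ec),\ldots$ of constant degree, with $c$ not divisible by $e$. The functor $(-)\langle U\rangle$ takes such a string to $J_k$, and takes disjoint union to tensor product. It therefore takes the associated graded to a sum of direct summands of modules $J_{k_1}\otimes\cdots\otimes J_{k_r}$, where the degrees $q_i$ of the strings have sum at most $q$.

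Either $k_i\geq3$ and $q_i=n(k_i-2)$, or $q_i\geq nk_i$. In both cases $\lfloor k_i/2\rfloor+1\leq2q_i/n$. So if $2q/n<g+2$ then Lemma \ref{lem:Lefschetz} applies to every one of these modules, and $\Ext^1(\bar\cP'^{\,q},K_H)=0$ by \eqref{eq:SW}. If this group is non-zero we therefore have $q-1\geq N$.\qed

\section{Descent from infinite genus}\label{sec:descent}

Choose disjoint discs in $\partial W_{g,1}$ indexed by $\bN\times\bN$. For a finite set $S\subset\bN=\{1,2,\ldots\}$, let $W(S,m)$ be the boundary connected sum of $W_{g,1}$ with a copy of $W_{1,1}$ at each disc indexed by $S\times\{1,\ldots,m\}$. It is diffeomorphic to $W_{g+m|S|,1}$. Let $\Diff(S,m)$ be its group of diffeomorphisms fixing a neighbourhood of the boundary, and $T(S,m)$ be the classifying space of the Torelli subgroup. Extension by the identity makes these functorial in $S$ and $m$, conjugation gives a based action of $\Diff(S,m)$ on $T(S,m)$, and $T(\emptyset,m)=T_g$.

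Omitting $m$ will mean taking the colimit as $m\to\infty$. Thus we have groups $\Diff(S)$, which we consider as discrete, acting on
$$H(S):=\mathrm{colim}_m\,H_n(W(S,m))=H\oplus\bigoplus_{s\in S}H^{(s)},$$
where each $H^{(s)}$ is infinite-dimensional.

\subsection{Systems of representations}
A \emph{system} $V$ consists of a $\Diff(S)$-representation $V(S)$ for each \emph{non-empty} finite $S\subset\bN$, together with compatible equivariant maps $V(S)\to V(S')$ for $S\subset S'$. We write $\lim^p$ and $\holim$ for derived limits over the poset of these sets $S$.

A finite module $M$ gives a system $\ul M(S):=\Hom(M,K_{H(S)})$, and $M\mapsto\ul M$ is exact by Lemma \ref{lem:Kostant}. The representable modules give the tensor powers of $\ul H:=H(-)$, and $L_\mu$ gives $\ul V_\mu:=V_\mu(H(-))$. Let $\cF_r$ be the class of systems having a finite filtration whose quotients are of the form $\ul V_\mu$ with $|\mu|\leq r$.

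\begin{lemma}\label{lem:systems}\mbox{}
\begin{enumerate}[(i)]
\item The class $\cF_r$ is closed under kernels, cokernels and extensions, and $\cF_r\otimes\cF_{r'}\subset\cF_{r+r'}$.
\item $\lim^p\ul M\cong\Ext^p(M,K_H)$ for every finite module $M$.
\item If $V\in\cF_r$ and $\lim^pV\neq0$ with $p\geq1$, then $2p+2\leq r$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Zariski density of the groups $G'_h$, each $\ul V_\mu(S)$ is an increasing union of irreducible representations of the groups $\Diff(S,m)$, so is irreducible. The maps $\ul V_\mu(S)\to\ul V_\mu(S')$ are injective, and the poset is directed. It follows that every non-zero map $\ul V_\mu\to\ul V_{\mu'}$ is an isomorphism. For any family of objects of an abelian category with this property, the objects finitely filtered by members of the family are closed under kernels, cokernels and extensions \cite[1.2]{Ringel}. Finally, $\ul V_\mu\otimes\ul V_{\mu'}$ is a summand of the joint kernel of some contractions on $\ul H^{\otimes|\mu|+|\mu'|}$. This proves (i).

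Sorting tensors by which $H^{(s)}$ they involve gives $H(S)^{\otimes r}=\bigoplus_{I\subset S}Z_I$, with $Z_\emptyset=H^{\otimes r}$ and $Z_I=0$ for $|I|>r$. On the cube of subsets of $\{1,\ldots,k\}$ with $k>r$, each summand is constant in some direction, so the cube is homotopy cartesian. Letting $k\to\infty$ gives
\begin{equation}\label{eq:tensors}
H^{\otimes r}\overset{\sim}\lra\holim\ul H^{\otimes r}.
\end{equation}
Applying this to a finite projective resolution of $M$ proves (ii). Part (iii) follows from (ii) and Lemma \ref{lem:Kostant} (ii), as $g\geq2$.
\end{proof}

Call a chain complex of systems $C$ \emph{tame} if $H_q(C)\in\cF_{3q/2}$ for all $q$; in particular $H_q(C)=0$ for $q<0$. By Lemma \ref{lem:systems} (iii), the homotopy limit of the $q$th Postnikov layer of $C$ then has homology only in degrees $\geq q/4$. So the Postnikov tower gives a convergent spectral sequence
\begin{equation}\label{eq:SS}
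\lim\nolimits^pH_q(C)\Longrightarrow H_{q-p}(\holim C),
\end{equation}
with finitely many terms in each total degree. If the homology of $C$ lies in degrees $\geq q$, then that of $\holim C$ lies in degrees $\geq q/4$.

\begin{lemma}\label{lem:Kunneth}
If $C$ and $C'$ are tame then so is $C\otimes C'$, and $\holim C\otimes\holim C'\to\holim(C\otimes C')$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
Tameness follows from Lemma \ref{lem:systems} (i). By the connectivity estimate just given, in any fixed degree we may replace $C$ and $C'$ by Postnikov truncations. By exactness we may then suppose that they are $\ul V_\mu$ and $\ul V_{\mu'}$. These have finite resolutions by summands of sums of tensor powers of $\ul H$, for which the claim is \eqref{eq:tensors}.
\end{proof}

\subsection{Rational homotopy groups}
We use the following facts from rational homotopy theory \cite{BG}. For a based nilpotent space $Z$ of finite rational type, let $\fm(Z)$ be a functorial cofibrant replacement of its non-unital algebra of reduced polynomial forms. Define chain complexes, covariant in $Z$, by
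$$C(Z):=\fm^\vee,\qquad F_r(Z):=(\fm/\fm^{r+1})^\vee\subset C(Z),\qquad\ell(Z):=F_1(Z).$$
Their homology may be computed from the minimal model. Thus $H_*(C(Z))=\tilde H_*(Z)$, the natural map $\Sym^r\ell\to F_r/F_{r-1}$ is a quasi-isomorphism, and $C/F_r$ has homology only in degrees $>r$. We have $H_q(\ell(Z))=\pi_q(Z)\otimes\bQ$ for $q\geq2$, and $\dim H_1(\ell(Z))$ is the rank of the nilpotent group $\pi_1(Z)$.

Applying these functors to $T(S,m)$ and letting $m\to\infty$ gives complexes $C(S)$, $F_r(S)$ and $\ell(S)$. For $S\neq\emptyset$ they form complexes of systems $C$, $F_r$ and $\ell$. By Theorem \ref{thm:KRW}, the naturality of $\Phi$, and \eqref{eq:dual} we have
\begin{equation}\label{eq:HC}
H_q(C)\cong\ul{\bar\cP^q}\in\cF_q\qquad(q>0),
\end{equation}
so $C$ is tame.

\begin{lemma}\label{lem:stablepi}
For $0<q<n$, evaluation on the classes $\kappa_{p_a}(v)$ identifies $H_q(\ell)$ with $\ul H$ if $n+q=4a$, and $H_q(\ell)=0$ if $4\nmid n+q$. For $q\geq n$ we have $H_q(\ell)\in\cF_{3(q-1)/2}$. In particular $\ell$ is tame.
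\end{lemma}

\begin{proof}
Let $S\neq\emptyset$, and take $m$ large compared with the degrees considered. By Lemma \ref{lem:split} the map $\Sym(\Pi)\to H^*(T(S,m))$ is injective, and is bijective in degrees $<n$. So $(\Sym(\Pi),0)$ is the part of the minimal model generated in degrees $<n$, which gives the first claim.

Dividing the minimal model by the ideal $(\Pi)$ gives the minimal model of the $(n-1)$-connected cover $X(S,m)$ of $T(S,m)$. As the cohomology is free over $\Sym(\Pi)$, restriction identifies $H^*(X(S,m))$ with $\bar A'_{g+m|S|}$. Hence $\tilde H_j(X(-))$ vanishes for $j<n$ and lies in $\cF_{3j/n}$ by \eqref{eq:size}. For $j\geq n\geq3$ we have $3j/n\leq3(j-1)/2$.

The cobar spectral sequence converges to $H_*(\Omega X(-))$. It starts from the tensor algebra on $\tilde H_*(X(-))$ shifted down by one degree, and has finitely many terms in each total degree. By Lemma \ref{lem:systems} (i) it follows that $H_{q-1}(\Omega X(-))\in\cF_{3(q-1)/2}$. For $q\geq n$, the Milnor--Moore theorem identifies $H_q(\ell)$ with the kernel of the reduced coproduct on this system, so it lies in the same class.
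\end{proof}

\begin{proposition}\label{prop:pidescent}
The map $\ell(T_g)\to\holim\ell$ is a quasi-isomorphism.
\end{proposition}

\begin{proof}
Its homotopy fibre is $D=\holim_kD_k$, where $D_k$ is the total homotopy fibre of the cube $S\mapsto\ell(S)$ on the subsets of $\ul k:=\{1,\ldots,k\}$.

\emph{Degrees $j\geq2$.} Fix $k\geq2$ and $m$, and put $W:=W(\ul k,m)$. Let $Q_s\subset W$ be the union of the thickened cocores of the $2m$ handles belonging to $s\in\ul k$. It has handle dimension $n$ relative to $Q_s\cap\partial W$. By \cite[Theorem B]{GK} the cube
$$S\longmapsto\Emb_\partial\bigl(\textstyle\bigcup_{s\notin S}Q_s,W\bigr)$$
is $(3-2n+k(n-2))$-cartesian. The complement of $\bigcup_{s\notin S}Q_s$ is $W(S,m)$ up to a collar, so isotopy extension gives fibre sequences
$$\Diff(S,m)\lra\Diff(\ul k,m)\lra\Emb_\partial\bigl(\textstyle\bigcup_{s\notin S}Q_s,W\bigr),$$
natural in $S$ and with constant middle term. Since $\Omega^2T(S,m)\simeq\Omega\Diff(S,m)$, the total homotopy fibre of $S\mapsto T(S,m)$ has $\pi_j=0$ for $2\leq j<3-2n+k(n-2)$.

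The reduced forms on $S^1$ are quasi-isomorphic to the algebra $\bQ[-1]$ with zero product. So there is a natural map of derived mapping spaces
$$\Omega Z\lra\mathrm{map}_{\mathrm{alg}}(\fm(Z),\bQ[-1])\simeq\mathrm{map}(\fm/\fm^2,\bQ[-1]),$$
which induces the isomorphisms $\pi_j(Z)\otimes\bQ\cong H_j(\ell(Z))$ for $j\geq2$. By the five lemma and induction on the dimension of the cube, it induces such isomorphisms for total homotopy fibres too, again for $j\geq2$. Letting $m\to\infty$ shows that $H_j(D_k)=0$ for $2\leq j<3-2n+k(n-2)$. As $n\geq3$ the upper bound tends to infinity with $k$, so the Milnor sequence gives $H_j(D)=0$ for $j\geq2$.

\emph{Degrees $j\leq1$.} Suppose that $q\geq n$ and $\lim^pH_q(\ell)\neq0$. By Lemmas \ref{lem:systems} (iii) and \ref{lem:stablepi}, either $p=0$ or $2p+2\leq3(q-1)/2$, and in both cases $q-p>2$. So by \eqref{eq:tensors} and \eqref{eq:SS}, $H_q(\holim\ell)$ vanishes for $q\leq0$, and for $q=1,2$ it is $H$ if $4\mid n+q$ and is zero otherwise. It remains to see that $H_q(\ell(T_g))\to H_q(\holim\ell)$ is onto for $q=1,2$ and injective for $q=1$.

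Let $q\in\{1,2\}$ and $n+q=4a$. As $2a<n$ there is an $\alpha\in\pi_{4a-1}(\SO(n))$ whose associated vector bundle $\zeta$ has $p_a(\zeta)\neq0$. Represent it by a smooth map $\alpha\colon D^{q-1}\times S^n\to\SO(n)$ which is trivial near $\partial D^{q-1}\times S^n\cup D^{q-1}\times\{*\}$. The diffeomorphisms $(x,y)\mapsto(x,\alpha(t,x)y)$ of $S^n\times S^n$ fix a disc and act trivially on homology, so after stabilising they give an element of $\pi_q(T_g)$. The corresponding $S^n\times S^n$-bundle over $S^q$ is the sphere bundle of $\zeta\oplus\mathbb R$ pulled back to $S^q\times S^n$. On it $\kappa_{p_a}(v)\neq0$, for $v$ the class of the second sphere. As $H$ is irreducible, this proves surjectivity.

By Kreck \cite{Kreck}, $\pi_1(T_g)$ is an extension of $\Hom(H_n(W_g;\bZ),S\pi_n\SO(n))$ by a finite group, where $S\pi_n\SO(n)$ is the image of $\pi_n\SO(n)$ in $\pi_n\SO(n+1)$. So its rank is $2g$ if $4\mid n+1$ and is $0$ otherwise. Injectivity for $q=1$ follows by comparing dimensions.
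\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
By Proposition \ref{prop:pidescent} and Lemma \ref{lem:Kunneth} the map $\ell(T_g)^{\otimes r}\to\holim\ell^{\otimes r}$ is a quasi-isomorphism. The same then holds for the summand $\Sym^r\ell\simeq F_r/F_{r-1}$, and by induction for $F_r$.

The complexes $F_r/F_{r-1}$ and $C$ are tame. The long exact sequences and Lemma \ref{lem:systems} (i) show that $F_r$ and $C/F_r$ are tame too. (A kernel or cokernel of a map in some $\cF_{r'}$ has its filtration quotients among those of the source or target respectively, as the $\ul V_\mu$ are the simple objects of this abelian category.) The homology of $C/F_r$ lies in degrees $>r$, so both $(C/F_r)(T_g)$ and $\holim C/F_r$ have homology only in degrees $>r/4$. As $r$ is arbitrary we conclude that
$$C(T_g)\overset{\sim}\lra\holim C.$$
Combining \eqref{eq:SS}, \eqref{eq:HC} and Lemma \ref{lem:systems} (ii), and restoring the class in degree $0$, gives the spectral sequence. Its edge homomorphism is induced by the maps $T_g\to T(S,m)$, so by naturality it is dual to $\Phi_g$.

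Filter $\bar A$ by the degree in $\Sym(\Pi)$. By Lemma \ref{lem:split} this gives $\ul{\bar\cP^q}$ a finite filtration with quotients $V\otimes\ul{\bar\cP'^{\,q'}}$, where $q'\leq q$ and $V$ is a summand of a sum of tensor powers of $\ul H$. By \eqref{eq:tensors} and Lemma \ref{lem:Kunneth}, $\lim^p$ of such a quotient is $(\lim V)\otimes\Ext^p(\bar\cP'^{\,q'},K_H)$. By Theorem \ref{thm:vanishing} this vanishes if $p\geq1$ and $q-p<N$. Hence the edge homomorphism $H_q(T_g)\to E_2^{0,q}$ is injective for $q<N$ and surjective for $q<N+1$.\qed

\section{Closed manifolds and diffeomorphism groups}\label{sec:consequences}

\subsection{Proof of Theorem \ref{thm:A}}\label{sec:closed}
Write $B:=B\Tor^+(W_g)$ and $E:=B\Tor^+(W_g,*)$, so that $\pi\colon E\to B$ is the universal $W_g$-bundle. Each $v\in H(g)$ has a unique extension $\bar v\in H^n(E)$ with $\pi_!(e\bar v)=0$, and $\bk_c(v_1\otimes\cdots\otimes v_r)=\pi_!(c\,\bar v_1\cdots\bar v_r)$. These classes satisfy (i)--(v) for all $g\geq 2$ \cite[Proposition 2.6 and Section 4]{RW}. We will build from $R$ an algebraic version of $H^*(E)$, and compare it with $\bar A_g$.

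By (i) there is an $R$-linear map
$$\textstyle\int\colon R\otimes\cW\otimes\Sym(H(g)[n])\lra R,\qquad\int c\,v_1\cdots v_r:=\bk_c(v_1\otimes\cdots\otimes v_r).$$
Let $\tilde R$ be the quotient of its source by the ideal of those $x$ with $\int xy=0$ for all $y$. In terms of
$$\delta=\sum_\alpha b_\alpha\otimes b_\alpha^\#:=\sum_ia_i\otimes a_i^\#+\tfrac1\chi(e\otimes1+1\otimes e)-\tfrac1{\chi^2}\bk_{e^2}\cdot1\otimes1,$$
relations (iii) and (iv) say that in $\tilde R$
\begin{equation}\label{eq:Frob}
\textstyle\int xy=\sum_\alpha\bigl(\int xb_\alpha\bigr)\bigl(\int b_\alpha^\#y\bigr),\qquad\sum_\alpha b_\alpha b_\alpha^\#=e.
\end{equation}
The first equation gives $y=\sum_\alpha b_\alpha\int b_\alpha^\#y$, so $\tilde R$ is spanned over $R$ by $1$, the $a_i$ and $e$. The matrix of the pairing $\int xy$ on these elements is invertible. So they form a basis, the pairing is perfect, and $\delta$ is its dual. Taking $y=p_i$ with $4i\leq n$ shows that $p_i=\frac1\chi\bk_{ep_i}$ lies in $R$.

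By the Leray--Hirsch theorem $1$, the $\bar a_i$ and $e$ likewise form a basis of $H^*(E)$ over $H^*(B)$, on which $\pi_!(xy)$ is perfect. So $v\mapsto\bar v$ defines a map of $\cW$-algebras $\tilde R\to H^*(E)$, which induces
\begin{equation}\label{eq:basechange}
H^*(B)\otimes_R\tilde R\cong H^*(E).
\end{equation}
Put $Q:=\tilde R/\cW_{>0}\tilde R$. The fibre sequence
\begin{equation}\label{eq:frames}
T_g\lra E\lra B\SO(2n)
\end{equation}
gives a map $Q\to H^*(T_g)$.

\begin{lemma}\label{lem:Q}
The map $\Phi_g$ factors through a surjection $\bar A_g\to Q$.
\end{lemma}

\begin{proof}
Consider the $Q$-algebra $F:=Q\otimes_R\tilde R$. It has a functional $\int\colon F\to Q$ satisfying \eqref{eq:Frob}, and multiplication defines a $Q$-algebra map $s\colon F\to Q$ which annihilates $\cW_{>0}$. For $4i\leq n$ the element $p_i\in F$ is a scalar, so equals $s(p_i)=0$. Thus $F$ is a $\cV$-algebra.

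Put $\tilde v:=v-s(v)$ and $u:=\sum_\alpha s(b_\alpha)b_\alpha^\#$. Then $\int uy=s(y)$ for all $y$, and $s(u)=s(e)=0$. The coefficient of $e$ in $u$ is $1/\chi$, so $1$, the $\tilde a_i$ and $u$ form a basis of $F$. We have $\int\tilde v\tilde w=\lambda(v,w)$ and $\int u=1$, while $\int1$, $\int\tilde v$, $\int u\tilde v$ and $\int u^2$ vanish. Therefore
$$\delta=\textstyle\sum_i\tilde a_i\otimes\tilde a_i^\#+u\otimes1+1\otimes u,$$
and for $x,y\in\ker(s)$ the equations \eqref{eq:Frob} give
$$\textstyle\sum_i\bigl(\int x\tilde a_i\bigr)\bigl(\int\tilde a_i^\#y\bigr)=\int xy,\qquad\sum_i\int x\tilde a_i\tilde a_i^\#=\int xe.$$
These are the relations \eqref{eq:rels}. Together with (v) they show that $\kappa_c(v_1\otimes\cdots\otimes v_r)\mapsto\int c\,\tilde v_1\cdots\tilde v_r$ defines a homomorphism $\bar A_g\to Q$.

Its image contains $s(v)=-\frac1\chi\int e\tilde v$. It therefore also contains
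$$\bk_c(v_1\otimes\cdots\otimes v_r)=\textstyle\int c\prod_i(\tilde v_i+s(v_i)),$$
and these elements generate $Q$. Finally, by \eqref{eq:basechange}, $H^*(T_g)\otimes_QF$ is the cohomology of the universal bundle over $T_g$. Here $\int$ becomes fibre integration and $s$ becomes restriction to the section, so the composition $\bar A_g\to Q\to H^*(T_g)$ is $\Phi_g$.
\end{proof}

Call a graded map \emph{good} if it is bijective in degrees $<N$ and injective in degrees $<N+1$. By Theorem \ref{thm:B} and Lemma \ref{lem:Q} the map $Q\to H^*(T_g)$ is good. In particular no differential in the Serre spectral sequence of \eqref{eq:frames} starts in total degree $<N$. Choose a graded linear section $Q\to\tilde R$. It follows that the composition
$$\cW\otimes Q\lra\tilde R\lra H^*(E)$$
is good. The first map is onto, by induction on the degree, so $\tilde R\to H^*(B\Tor^+(W_g,*))$ is good. By \eqref{eq:basechange} the map $R\to H^*(B)$ is a direct summand of this one, so is good too.\qed

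\subsection{Proof of Corollary \ref{cor:C}}
We use Borel's theorem in the form of \cite[Theorem 2.3]{KRW}, where the range is due to Tshishiku. It says that if $g\geq3+\eta$ and $V$ is an algebraic representation, then
$$\bQ[\sigma_{4j-2n}\mid4j>2n]\otimes V^{G'_g}\lra H^*(G'_g;V)$$
is an isomorphism for $*<g-\eta$. The classes $\sigma_i$, of degree $i$, are compatible with stabilisation. Consider the spectral sequence
$$H^p(G'_g;H^q(T_g)\otimes V_\mu^\vee)\Longrightarrow H^{p+q}(B\Diff(W_g,D^{2n});V_\mu^\vee).$$
As $g<N$, Theorem \ref{thm:B} identifies its $E_2$-page in total degrees $<g-\eta$ with $\bQ[\sigma_{4j-2n}]\otimes[\bar A_g\otimes V_\mu^\vee]^{G'_g}$.

The representation $V_\mu^\vee$ is a summand of $H^{\otimes|\mu|}$. By the first fundamental theorem of invariant theory, $[\bar A_g\otimes H^{\otimes|\mu|}]^{G'_g}$ is spanned by contractions of products of twisted Miller--Morita--Mumford classes and copies of the invariant form. These are defined on $B\Diff(W_g,D^{2n})$ \cite[Section 2.1]{RW}. So no differential starts in total degree $<g-\eta$, and $E_2=E_\infty$ in these degrees. The same holds in genus $g+1$.

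Dually, it remains to show that the coinvariants $[\Hom(M,K_H)\otimes V_\mu]_{G'_g}$ are unchanged by stabilisation, for $M=\bar\cP^q$ and $q<g$. This $M$ is supported in sizes $<g$, where the expression is exact in $M$ by Lemma \ref{lem:Kostant}. So we may take $M=L_{\mu'}$ with $|\mu'|<g$. In both genera $[V_{\mu'}\otimes V_\mu]_{G'}$ vanishes unless $\mu'=\mu$. If $\mu'=\mu$ then the intersection form identifies it with $\bQ$, compatibly with stabilisation.\qed

\section{Unstable classes for odd $n$}\label{sec:odd}

In this section $n$ is odd. We first give an upper bound for the stable range, using an analogue of Looijenga's vanishing theorem for surfaces \cite{Looijenga}. Like the relations of Grigoriev \cite{Grigoriev}, it comes from the fact that classes of odd degree square to zero.

\begin{proposition}\label{prop:upper}
We have $e^g=0\in H^{2ng}(B\Tor^+(W_g,*))$. Consequently $\Phi_g$ is not surjective in some degree $\leq2ng-1$.
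\end{proposition}

\begin{proof}
The universal bundle $\pi$ over $E=B\Tor^+(W_g,*)$ has a section, which defines classes $\tilde v$ as in Section \ref{sec:stable}. For classes $x$ and $y$ vanishing on the section, the contraction formula \cite[Lemma 3.9]{KRW} gives
$$\textstyle\sum_i\pi_!(x\tilde a_i)\,\pi_!(\tilde a_i^\#y)=\pi_!(xy)+e\cdot\pi_!(x)\,\pi_!(y).$$
Take $x=y=\tilde v\tilde w$ with $\lambda(v,w)=1$, so that $xy=0$ and $\pi_!(x)=1$. Then $e=\sum_iz(a_i)z(a_i^\#)$, where $z(a):=\pi_!(\tilde v\tilde w\tilde a)$ has odd degree $n$. As $z(v)=z(w)=0$ the image of $z$ has dimension at most $2g-2$, so $e^g=0$.

Thus $e^g$ is hit by a differential in the Serre spectral sequence of \eqref{eq:frames}, and so $H^*(E)\to H^*(T_g)$ is not onto in some degree $\leq2ng-1$. The image of this map contains that of $\Phi_g$.
\end{proof}

The spectral sequence of Theorem \ref{thm:B} can also be used to exhibit unstable classes.

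\begin{proposition}
In degree $N(n,2)=2n-1$ the cokernel of $\Phi_2$ contains $V_{2,2}$.
\end{proposition}

\begin{proof}
Let $M\subset\cP^{2n}$ be spanned by the partitions whose labels are powers of $e$. On a set of size $6$ both $M$ and $\bar\cP'^{\,2n}$ have as basis the partitions into two triples labelled by $1$, which gives $S^{(6)}\oplus S^{(4,2)}$. Both vanish on larger sets. So for $\mu=(2,2,1,1)=(4,2)^T$ there is a surjection $M\to L_\mu$ which factors through $\bar\cP^{2n}$. Let $M_0$ be its kernel.

In the notation of the proof of Lemma \ref{lem:Kostant}, with $g=2$, we have $z=(1,-2,-5,-6,\ldots)$. So $p=1$ and $\tau=(2,2)$, and Kostant's theorem gives $\Ext^1(L_\mu,K_H)=V_{2,2}$. On a set of size $4$, $M$ is spanned by partitions with parts of sizes $(4)$ or $(3,1)$, so it does not contain $S^{(2,2)}$. Hence $V_{2,2}$ does not occur in $\Hom(M_0,K_H)$, and the composition
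$$\Ext^1(L_\mu,K_H)\lra\Ext^1(\bar\cP^{2n},K_H)\lra\Ext^1(M,K_H)$$
is injective. Thus $V_{2,2}\subset E_2^{1,2n}$. No differential can enter this position, and the targets of those leaving it vanish by Theorem \ref{thm:B}. So $V_{2,2}$ occurs in the kernel of the edge homomorphism on $H_{2n-1}(T_2)$, and dually in the cokernel of $\Phi_2$.
\end{proof}

\begin{thebibliography}{MPPRW24}

\bibitem[BB18]{BB} A.~Berglund and J.~Bergstr\"om, \emph{Hirzebruch $L$-polynomials and multiple zeta values}, Math. Ann. \textbf{372} (2018).

\bibitem[BG76]{BG} A.~K. Bousfield and V.~K. A.~M. Gugenheim, \emph{On PL de Rham theory and rational homotopy type}, Mem. Amer. Math. Soc. \textbf{8} (1976), no.~179.

\bibitem[FNW21]{FNW} M.~Felder, F.~Naef, and T.~Willwacher, \emph{Stable cohomology of graph complexes}, arXiv:2106.12826.

\bibitem[Gai26]{Gaifullin} A.~A. Gaifullin, \emph{Finite generation, algebraicity, and representation stability for homology of Torelli groups}, arXiv:2606.13517.

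\bibitem[GK15]{GK} T.~G. Goodwillie and J.~R. Klein, \emph{Multiple disjunction for spaces of smooth embeddings}, J. Topol. \textbf{8} (2015).

\bibitem[Gri17]{Grigoriev} I.~Grigoriev, \emph{Relations among characteristic classes of manifold bundles}, Geom. Topol. \textbf{21} (2017).

\bibitem[GRW18]{GRW18} S.~Galatius and O.~Randal-Williams, \emph{Homological stability for moduli spaces of high dimensional manifolds. I}, J. Amer. Math. Soc. \textbf{31} (2018).

\bibitem[Gu\`e25]{Gues} N.~Gu\`es, \emph{Periodicity in the homology of moduli spaces of disconnected submanifolds}, arXiv:2512.11637.

\bibitem[How95]{Howe} R.~Howe, \emph{Perspectives on invariant theory: Schur duality, multiplicity-free actions and beyond}, The Schur lectures (1992), Israel Math. Conf. Proc., vol.~8, 1995.

\bibitem[Hum72]{Humphreys} J.~E. Humphreys, \emph{Introduction to Lie algebras and representation theory}, Graduate Texts in Mathematics, vol.~9, Springer, 1972.

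\bibitem[Kos61]{Kostant} B.~Kostant, \emph{Lie algebra cohomology and the generalized Borel--Weil theorem}, Ann. of Math. \textbf{74} (1961).

\bibitem[Kra19]{Krannich} M.~Krannich, \emph{A note on rational homological stability for automorphisms of manifolds}, arXiv:1903.09597.

\bibitem[Kre79]{Kreck} M.~Kreck, \emph{Isotopy classes of diffeomorphisms of $(k-1)$-connected almost-parallelizable $2k$-manifolds}, Algebraic topology, Aarhus 1978, Lecture Notes in Math., vol.~763, Springer, 1979.

\bibitem[KRW20a]{KRW} A.~Kupers and O.~Randal-Williams, \emph{On the cohomology of Torelli groups}, Forum Math. Pi \textbf{8} (2020).

\bibitem[KRW20b]{KRWalg} A.~Kupers and O.~Randal-Williams, \emph{The cohomology of Torelli groups is algebraic}, Forum Math. Sigma \textbf{8} (2020).

\bibitem[KRW25]{KRWdiscs} A.~Kupers and O.~Randal-Williams, \emph{On diffeomorphisms of even-dimensional discs}, J. Amer. Math. Soc. \textbf{38} (2025).

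\bibitem[Loo95]{Looijenga} E.~Looijenga, \emph{On the tautological ring of $\mathcal M_g$}, Invent. Math. \textbf{121} (1995).

\bibitem[MPPRW24]{MPPRW} J.~Miller, P.~Patzt, D.~Petersen, and O.~Randal-Williams, \emph{Uniform twisted homological stability}, arXiv:2402.00354.

\bibitem[Rin76]{Ringel} C.~M. Ringel, \emph{Representations of $K$-species and bimodules}, J. Algebra \textbf{41} (1976).

\bibitem[RW23]{RW} O.~Randal-Williams, \emph{On the cohomology of Torelli groups. II}, arXiv:2301.01062.

\bibitem[Sie22]{Sierra} I.~Sierra, \emph{Homological stability of diffeomorphism groups of high dimensional manifolds via $E_k$-algebras}, arXiv:2209.10243.

\bibitem[SS15]{SS} S.~V Sam and A.~Snowden, \emph{Stability patterns in representation theory}, Forum Math. Sigma \textbf{3} (2015).

\bibitem[SSW13]{SSW} S.~V Sam, A.~Snowden, and J.~Weyman, \emph{Homology of Littlewood complexes}, Selecta Math. (N.S.) \textbf{19} (2013).

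\end{thebibliography}

\end{document}
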